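\documentclass[11pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sing}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}

\title{Compactness without Area Bounds for Stable Minimal Hypersurfaces}
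\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a compactness and regularity theorem for complete two-sided stable
minimal immersions in $\R^{n+1}$, in arbitrary dimension. No area bound,
properness or embeddedness is assumed. Pointed limits are singular only where
their own curvature blows up, their singular sets are removable for $W^{1,2}$,
and the singular points of locally finite area have codimension at least
seven. The proof rests on two estimates: near-flatness on one ball propagates
to every larger ball, and a single value of the Green function bounds the
area. The first estimate also holds for anisotropic integrands in an explicit
$C^2$ neighborhood of area. It yields a strong halfspace theorem for two
stable hypersurfaces and the sharp form of the do Carmo--Peng flatness
criterion.
\end{abstract}

\maketitle

\section{Introduction}

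Rigidity theorems for minimal hypersurfaces usually rest on a compactness
theorem, and compactness usually rests on an area bound. Halfspace theorems
illustrate this well. The Hoffman--Meeks theorem \cite{HM} has no analogue for
general minimal hypersurfaces of dimension $n\ge3$, because the catenoid then
lies in a slab. Rigidity does hold for minimizing boundaries, by
Bombieri--Giusti \cite{BG} for area and by Yang \cite{Yang} for every smooth
uniformly elliptic anisotropic perimeter. Yang's argument combines compactness
of blow-downs with thin-slab regularity, and both depend on the area bound
that a minimizer obtains by comparison.

For stable hypersurfaces the corresponding theory is due to Schoen--Simon
\cite{SS}. Bellettini \cite{Bel}, Hong--Li--Wang \cite{HLW24} and Minter--Xiao
\cite{MX} extended it to immersions. All of these results assume an area bound.
For $n\le6$ the assumption is now known to be unnecessary, since complete
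two-sided stable minimal hypersurfaces are flat
\cite{FCS,CL24,CLMS,Maz,HLW26}. Anisotropic versions for integrands near area
are in \cite{CL23,LX}.

For $n\ge7$ there are nonflat examples, and in high dimensions stability does
not imply an area bound; see Remark~\ref{rem:examples}. The available results
in these dimensions recover such a bound from another hypothesis.
Colding--Minicozzi \cite{CM26} obtain it for proper immersions whose height
grows sublinearly, and deduce that the stable ones are flat. Florit-Simon
\cite{FS} obtains it from an intrinsic area bound.

This paper develops a compactness theory that applies even when the area bound
is false. The difficulty is that a sheet with well controlled geometry might be
attached, along a very small set, to a region of arbitrarily large area. A
cutoff function placed in that region has uncontrolled energy, so the usual
test functions in the stability inequality give no information.

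Let $n\ge3$. Let $\Phi\in C^\infty(\R^{n+1}\setminus\{0\})$ be positive and
positively one-homogeneous, and suppose that
\begin{equation}\label{eq:pinch}
 |\tau|^2\le D^2\Phi(\nu)[\tau,\tau]\le(1+\delta_n)|\tau|^2
 \quad\text{for }\nu\in\mathbb S^n,\ \tau\perp\nu,
 \qquad \delta_n:=\tfrac12n^{-3/2}.
\end{equation}
The main example is the area integrand $\Phi(z)=|z|$. For an immersion
$X:\Sigma^n\to\R^{n+1}$ with unit normal $\nu$, put $A:=-d\nu$ and
$\Psi:=D^2\Phi(\nu)|_{T\Sigma}$.

\begin{definition}
A \emph{stable hypersurface} is a smooth immersion $X:\Sigma\to\R^{n+1}$ of a
connected $n$-manifold without boundary, with a global unit normal, such that
\begin{equation}\label{eq:stable}
 \tr(\Psi A)=0,\qquad
 \int_\Sigma\tr(\Psi A^2)\varphi^2\le
 \int_\Sigma\langle\Psi\nabla\varphi,\nabla\varphi\rangle
 \quad\text{for all }\varphi\in C_c^\infty(\Sigma).
\end{equation}
\end{definition}

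These are the first and second variation conditions for
$\int_\Sigma\Phi(\nu)$. The distance $d$ and the balls $B_s(x)$ are always
intrinsic, and $|E|$ denotes the area of $E\subset\Sigma$. On a complete
nonflat $\Sigma$, the \emph{regularity scale} is the positive $1$-Lipschitz
function
\[
 r(x):=\sup\{s>0:\ |A|\le s^{-1}\text{ on }B_s(x)\}.
\]
We say that $(\Sigma_j,p_j)$ \emph{converges} to $(\Sigma,p)$ if there are open
sets $U_j$ exhausting $\Sigma$ and embeddings $\iota_j:U_j\to\Sigma_j$ such
that $\iota_j(p)=p_j$ and $X_j\circ\iota_j\to X$ in $C^\infty_{\rm loc}$. The
limit may be incomplete. Its \emph{singular set} is
$\Sing:=\overline\Sigma\setminus\Sigma$, where $\overline\Sigma$ is the metric
completion, to which $X$ extends continuously. We write $G$ for the minimal
positive Green function of the Laplacian, which exists on every stable
hypersurface.

\begin{theorem}[Compactness without area bounds]\label{thm:compact}
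Let $\Phi$ satisfy \eqref{eq:pinch}. Let $\Sigma_j$ be complete nonflat stable
hypersurfaces, let $p_j\in\Sigma_j$ be arbitrary, and translate and dilate so
that $X_j(p_j)=0$ and $r(p_j)=1$. Then a subsequence converges to a stable
hypersurface $(\Sigma,p)$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Sigma$ is not flat, and $|A|$ is unbounded near every point of $\Sing$.
\item $C_c^\infty(\Sigma)$ is dense in $W^{1,2}(\Sigma)$.
\item Suppose that $\Phi$ is the area integrand. Let $\Sing_0$ be the set of
points of $\Sing$ that have a neighborhood of finite area. Then $X(\Sing_0)$
has Hausdorff dimension at most $n-7$. Moreover, $G(p,x)\to0$ as $x$ tends to
any point of $\Sing\setminus\Sing_0$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:examples}
The existence of a limit is elementary, and the content of the theorem lies in
(a)--(c). Stability is needed: a catenoid with base points going to infinity
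converges to a punctured hyperplane, contrary to (a). The dimension $n-7$ is
attained by blowing down the product of $\R^{n-7}$ with a Hardt--Simon leaf
\cite{HS} of the Simons cone.

Singular points of infinite area do occur. For $n\ge8$ the minimal cone over
$\mathbb S^1\times\mathbb S^{n-2}$ is minimizing, and one of its Hardt--Simon
leaves is diffeomorphic to $\mathbb S^1\times\R^{n-1}$. The universal cover of
this leaf is complete, and it is stable by \cite{FCS}. It blows down to the
universal cover of the punctured cone, where every neighborhood of the vertex
has infinite area.
\end{remark}

The central step is the following lower bound for the curvature.

\begin{theorem}[Propagation of flatness]\label{thm:prop}
Let $\Phi$ satisfy \eqref{eq:pinch} and let $t\in(0,1]$. There is
$c=c(n,\Phi,t)>0$ such that every complete nonflat stable hypersurface satisfies
\begin{equation}\label{eq:prop}
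 \sup_{B_{t\,r(x)}(x)}|A|\ge\frac{c}{r(x)}\qquad\text{for all }x\in\Sigma .
\end{equation}
\end{theorem}

In particular, for every $R>1$ there is $\eps=\eps(n,\Phi,R)>0$ such that
\[
 |A|\le\eps\ \text{ on }B_1(x)\quad\Longrightarrow\quad
 |A|\le R^{-1}\ \text{ on }B_R(x).
\]
Nothing except completeness and stability is assumed outside $B_1(x)$.
Part (c) of Theorem~\ref{thm:compact} requires a second estimate.

\begin{theorem}[The Green function bounds the area]\label{thm:green}
Let $\Phi$ be the area integrand and let $\eta>0$. There are $\beta,\Lambda>0$,
depending only on $n$ and $\eta$, with the following property. Let $x,y$ be
points of a complete stable hypersurface and let $R>0$ satisfy
\[
 d(x,y)\ge R,\qquad G(x,y)\ge\eta R^{2-n}.
\]
Then the component $\Omega$ of $\{|X-X(x)|<\beta R\}$ containing $x$ is
relatively compact, and
\begin{equation}\label{eq:area}
 |\Omega\cap\{|X-X(x)|<s\}|\le\Lambda s^n\qquad\text{for all }s>0 .
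\end{equation}
Consequently, $\Sigma$ is proper with Euclidean area growth if and only if
$\limsup_{y\to\infty}d(x,y)^{n-2}G(x,y)>0$.
\end{theorem}

Theorem~\ref{thm:prop} can take the place of the blow-down in rigidity
arguments. We give three applications.

\begin{corollary}\label{cor:rigid}
Let $\Phi$ satisfy \eqref{eq:pinch}, let $\Sigma$ be a complete stable
hypersurface, and let $p\in\Sigma$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each $q>0$ there is $\eps=\eps(n,\Phi,q)>0$ such that $\Sigma$ is a
hyperplane whenever
$\liminf_{R\to\infty}R^{q-n}\int_{B_R(p)}|A|^q<\eps$.
\item There is $\eps=\eps(n,\Phi)>0$ such that $\Sigma$ is a hyperplane whenever
$X\cdot e+\eps\,d(p,\cdot)$ is bounded below for some $e\in\mathbb S^n$.
\item \textup{(Strong halfspace theorem.)} Suppose that $\Phi$ is even. If the
image of a second complete stable hypersurface has positive distance from
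$X(\Sigma)$, then the two are parallel hyperplanes.
\end{enumerate}
\end{corollary}

For $q=2$, do Carmo--Peng \cite{dCP} required $\int_{B_R}|A|^2$ to grow with an
exponent below $2+\sqrt{8/n}$. The Hardt--Simon leaves of a regular cone show
that the exponent $n-q$ in (i) is optimal for $q<n$. They also show that
positive distance in (iii) cannot be weakened to disjointness. Part (ii)
contains the stable Bernstein theorem of \cite{CM26}.

\begin{remark}
The integrand must satisfy \eqref{eq:pinch} and the hypersurfaces must be
smooth, so Corollary~\ref{cor:rigid} does not contain the theorem of
\cite{Yang}. We give no dimension bound for $\Sing\setminus\Sing_0$. We also do
not prove that a complete stable hypersurface has points of large regularity
scale.
\end{remark}

Our basic device is to replace cutoff functions by the potential $f$ of a unit
source placed on a nearly flat ball. Its energy is bounded independently of the
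area of $\Sigma$. The Bochner formula and stability give an $L^2$ bound for its
Hessian, in the spirit of Schoen--Yau \cite{SY} and Cao--Shen--Zhu \cite{CSZ}.
If the tilt is small in the measure $|\nabla f|^2$, a Pohozaev identity forces
$f$ to be close either to the Euclidean potential or to zero. This separates a
sheet from the rest of $\Sigma$ at small cost, and an iteration shows that the
rest is absent. If the tilt is not small, we obtain a Hardy inequality near the
ball. Summed over scales, it confines $f$ to the flat region, so the tilt is
small after all. Green functions have also been used for the stable Bernstein
problem in low dimensions \cite{CL24,CCMMR}.

Section~\ref{sec:prelim} collects the known tools, and Section~\ref{sec:necks}
excludes small necks. Sections~\ref{sec:potential} and \ref{sec:prop} prove
Theorem~\ref{thm:prop} and Corollary~\ref{cor:rigid}. Theorem~\ref{thm:green}
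is proved in Section~\ref{sec:green}, and Theorem~\ref{thm:compact} in
Section~\ref{sec:compact}.

\section{Preliminaries}\label{sec:prelim}

We need the Sobolev inequality and its standard consequences, the local graph
structure, and an estimate for the tilt. Until Section~\ref{sec:compact},
$\Sigma$ is a complete stable hypersurface. Constants $C,c>0$ depend only on
$n$ and $\Phi$ unless stated otherwise. We write $H:=\tr A$ and
$2^*:=2n/(n-2)$.

\begin{lemma}\label{lem:basic}
For every compactly supported $\varphi\in W^{1,2}(\Sigma)$,
\begin{equation}\label{eq:sob}
 \int|A|^2\varphi^2+\|\varphi\|_{2^*}^2\le C\int|\nabla\varphi|^2 .
\end{equation}
Moreover, $\kappa:=(1-\frac1{2n})|A|^2$ satisfies
\begin{equation}\label{eq:ric}
 \Ric\ge-\kappa,\qquad \int\kappa\varphi^2\le\theta\int|\nabla\varphi|^2,
 \qquad\theta:=\Bigl(1-\frac1{2n}\Bigr)(1+\delta_n)<1 .
\end{equation}
\end{lemma}

\begin{proof}
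By \eqref{eq:pinch} and \eqref{eq:stable},
$\int|A|^2\varphi^2\le(1+\delta_n)\int|\nabla\varphi|^2$. The Michael--Simon
inequality \cite{MS} gives
$\|\varphi\|_{2^*}^2\le C\int(|\nabla\varphi|^2+H^2\varphi^2)$, and
\eqref{eq:sob} follows.

Let $\lambda_i$ be the principal curvatures. In a principal frame,
$H=\sum(1-\Psi_{ii})\lambda_i$, so $|H|\le\delta_n\sqrt n\,|A|=|A|/(2n)$.
Cauchy--Schwarz gives $(H-\lambda_i)^2\le(n-1)(|A|^2-\lambda_i^2)$. Hence
\[
 -\Ric_{ii}=\lambda_i^2-H\lambda_i
 \le\frac{n-1}{n}|A|^2+\Bigl(1-\frac2n\Bigr)|H||A|\le\kappa . \qedhere
\]
\end{proof}

Let $\D\subset L^{2^*}$ be the completion of $C_c^\infty(\Sigma)$ in the norm
$\|\nabla\varphi\|_2$. Lemma~\ref{lem:basic} extends to $\D$. The following two
estimates come from De Giorgi--Moser iteration and use only the Sobolev
inequality, with no upper bound on area; see \cite{SC} for the method. If
$u\ge0$ is subharmonic in $B_s(x)$, then
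\begin{equation}\label{eq:mean}
 u(x)^q\le Cs^{-n}\int_{B_s(x)}u^q\qquad\text{for }q=2\text{ and }q=2^* .
\end{equation}
In particular $|B_s(x)|\ge cs^n$. If $u\in\D$ and $0\le-\Delta u\le\one_E$, then
\begin{equation}\label{eq:stamp}
 0\le u\le C|E|^{2/n}.
\end{equation}

Fix $a:=1/100$ and suppose that $\Sigma$ is not flat. For $t\le10a$, the point
$x$ has a neighborhood $P_t(x)$ that is a graph of slope at most one over the
disk of radius $t\,r(x)$ in $T_x\Sigma$. It satisfies
$B_{t\,r(x)}(x)\subset P_t(x)\subset B_{2t\,r(x)}(x)$. After scaling to
$r(x)=1$, Schauder theory bounds all derivatives of the graph. Put
\[
 P(x):=P_a(x),\qquad \alpha(x):=r(x)\sup_{P(x)}|A| .
\]

\begin{lemma}[Unique continuation]\label{lem:uc}
Let $\gamma_j$ be paths in $\Sigma_j$ starting at $x_j$. Suppose that their
lengths are bounded and that $r$ has a positive lower bound on them, uniformly
in $j$. If $\sup_{B_t(x_j)}|A|\to0$ for some $t>0$, then
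$\sup_{\gamma_j}|A|\to0$.
\end{lemma}

\begin{proof}
Cover $\gamma_j$ by a chain of boundedly many graphs of a fixed size, each
centered well inside its predecessor. Along a subsequence, each graph converges
smoothly to a solution of an elliptic equation $a_{ik}(Du)u_{ik}=0$. By unique
continuation, a solution that is affine on an open set is affine. So the limits
are flat one after another.
\end{proof}

The next lemma is Schoen's inequality \cite{SS} together with Bellettini's
iteration \cite{Bel}. We include the proof because we need it for intrinsic
balls and anisotropic integrands.

\begin{lemma}[Tilt estimates]\label{lem:tilt}
Let $e\in\mathbb S^n$ and $g:=(1-(\nu\cdot e)^2)^{1/2}$. Then
\begin{equation}\label{eq:schoen}
 \|g\psi\|_{2^*}^2\le C\int g^2|\nabla\psi|^2\qquad\text{for }\psi\in\D .
\end{equation}
There are also $\ell_0,\eps_0>0$, depending only on $n$ and $\Phi$, such that
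$|\{g>\ell_0\}\cap B_R(p)|\le\eps_0R^n$ implies $r(p)\ge cR$.
\end{lemma}

\begin{proof}
Put $\LL u:=\dv(\Psi\nabla u)$ and $V:=\tr(\Psi A^2)\le2|A|^2$. Translation
invariance gives $\LL\nu+V\nu=0$. Let $\nu':=\nu-(\nu\cdot e)e$, so that
$g=|\nu'|$ and $|\nabla g|\le|A|$. At a point where $g>0$, choose an
orthonormal basis $\tau_2,\dots,\tau_n$ of $\{e,\nu\}^\perp$ and complete it to
a tangent frame by $\tau_1$. Then
\[
 g(\LL g+Vg)=\langle\Psi\nabla\nu',\nabla\nu'\rangle
 -\langle\Psi\nabla g,\nabla g\rangle
 =\sum_{i\ge2}\langle\Psi A\tau_i,A\tau_i\rangle\ge c_1|A|^2
\]
for some $c_1\in(0,1]$. Indeed, the sum controls every entry of $A$ except
$A_{11}$, and $\tr(\Psi A)=0$ controls that entry.

Let $0<\ell\le c_1/4$ and $w:=(g-\ell)_+$. On $\{w>0\}$ we have
$\LL g+Vw\ge c_1|A|^2/(2g)$. Inserting $w\psi$ in \eqref{eq:stable}, with $\psi$
Lipschitz and compactly supported, and integrating by parts gives
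\begin{equation}\label{eq:cacc}
 \int_{\{w>0\}}\frac wg\,|A|^2\psi^2\le C\int w^2|\nabla\psi|^2 .
\end{equation}
Letting $\ell\to0$, we get $\int|\nabla(g\psi)|^2\le C\int g^2|\nabla\psi|^2$.
Now \eqref{eq:schoen} follows from \eqref{eq:sob} and approximation.

For the second statement, scale to $R=1$. By \eqref{eq:cacc} and
\eqref{eq:sob}, $\|w^{3/2}\psi\|_{2^*}^2\le C\int w^2|\nabla\psi|^2$. Put
$\ell_0:=c_1/8$ and
\[
 m_i:=\bigl|\{g>(2-2^{-i})\ell_0\}\cap B_{(1+2^{-i})/2}(p)\bigr| .
\]
Distance cutoffs give $m_{i+1}^{(n-2)/n}\le C\,32^i\,m_i$, so $m_i\to0$ if
$m_0$ is small. Hence $g\le2\ell_0\le1/4$ on $B_{1/2}(p)$. Every point of
$B_{1/4}(p)$ is then the center of a graph of slope at most one over a disk of
radius $1/8$ in $e^\perp$. Interior estimates for Lipschitz solutions give
$|A|\le C$ on $B_{1/4}(p)$.
\end{proof}

Finally, we record the compactness theorem with an area bound. It is used only
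for Theorem~\ref{thm:compact}(c). It is due to \cite{SS} for embeddings, and to
\cite{Bel} and \cite[Corollary~1.3]{HLW24} for immersions; see also \cite{MX}.

\begin{proposition}\label{prop:SS}
Let $M_j$ be smooth two-sided stable minimal hypersurfaces for the area
integrand, properly immersed in an open ball $U\subset\R^{n+1}$, with uniformly
bounded areas. After passing to a subsequence, there is a relatively closed set
$Z\subset U$ of Hausdorff dimension at most $n-7$ such that the second
fundamental forms of the $M_j$ are uniformly bounded over each compact subset
of $U\setminus Z$.
\end{proposition}

\section{A Hessian estimate and the absence of small necks}\label{sec:necks}

In this section, we show that two substantial parts of an intrinsic ball cannot
be separated at small cost. This is a local and quantitative counterpart of the
one-end theorem of \cite{CSZ}, whose anisotropic version is in \cite{CL23}.

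\begin{lemma}[Hessian estimate]\label{lem:hess}
Let $\psi$ be Lipschitz with compact support, and let $u$ be of class $W^{2,2}$
near that support. Then
\begin{equation}\label{eq:hess}
 \int\bigl|\nabla(\psi|\nabla u|)\bigr|^2
 \le C\int\psi^2(\Delta u)^2+C\int|\nabla\psi|^2|\nabla u|^2 .
\end{equation}
If $\nabla u$ and $\Delta u$ lie in $L^2(\Sigma)$, then $|\nabla u|\in\D$, with
norm at most $C\|\Delta u\|_2$.
\end{lemma}

\begin{proof}
The integrated Bochner formula reads
\[
 \int\psi^2\bigl(|\nabla^2u|^2+\Ric(\nabla u,\nabla u)-(\Delta u)^2\bigr)
 =2\int\psi\bigl(\Delta u\,\nabla u\cdot\nabla\psi
 -\nabla^2u(\nabla u,\nabla\psi)\bigr).
\]
By \eqref{eq:ric},
\[
 -\int\psi^2\Ric(\nabla u,\nabla u)
 \le\theta\int\bigl(|\psi||\nabla^2u|+|\nabla\psi||\nabla u|\bigr)^2 .
\]
Since $\theta<1$, Young's inequality bounds $\int\psi^2|\nabla^2u|^2$ by the
right side of \eqref{eq:hess}. This proves \eqref{eq:hess}. The last statement
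follows by using distance cutoffs that tend to one.
\end{proof}

\begin{proposition}[No small necks]\label{prop:neck}
For all $\Lambda,\tau>0$ there is $\eps=\eps(n,\Phi,\Lambda,\tau)>0$ with the
following property. Suppose that $\chi\in W^{1,2}(B_s(p);[0,1])$ satisfies
\[
 \int_{B_s(p)}|\nabla\chi|^2\le\eps s^{n-2},\qquad
 |\{0<\chi<1\}|\le\Lambda s^n .
\]
Then one of the sets $\{\chi=0\}$ and $\{\chi=1\}$ meets $B_{s/2}(p)$ in area at
most $\tau s^n$.
\end{proposition}

\begin{proof}
Scale to $s=1$ and write $B_t=B_t(p)$. For a measurable set $E$, define
\[
 K(E,t):=\min_{u\in W^{1,2}(B_t)}\int_{B_t}|\nabla u|^2+(u-\one_E)^2 .
\]
Let $1/2\le t-\delta<t\le1$ and suppose that $K:=K(E,t)\le1$. We claim that
some set $E'$ satisfies
\begin{equation}\label{eq:improve}
 |(E\triangle E')\cap B_t|\le4K,\qquad
 K(E',t-\delta)\le C\delta^{-6}K^{1+2/n}.
\end{equation}

Let $u$ be the minimizer and put $E':=\{u>1/2\}$. The first inequality is
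Chebyshev's, which also shows that $T:=\{1/4<u<3/4\}$ has area at most $16K$.
Since $\Delta u=u-\one_E$, \eqref{eq:hess} and \eqref{eq:sob} give
$\|\nabla u\|^2_{L^{2^*}(B_{t-\delta/2})}\le C\delta^{-2}K$. By H\"older's
inequality,
\[
 \int_{T\cap B_{t-\delta/2}}|\nabla u|^2\le C\delta^{-2}K^{1+2/n}.
\]
Next apply \eqref{eq:sob} to $(1/4-|u-1/2|)_+$ times a cutoff between
$B_{t-\delta}$ and $B_{t-\delta/2}$. This gives
\[
 |\{1/3<u<2/3\}\cap B_{t-\delta}|
 \le C(\delta^{-2}K)^{n/(n-2)}\le C\delta^{-6}K^{1+2/n}.
\]
Using $\min\{1,(3u-1)_+\}$ as a competitor for $K(E',t-\delta)$ proves
\eqref{eq:improve}.

Starting from a set $E_0$, iterate \eqref{eq:improve} along the radii
$t_i=(1+2^{-i})/2$. The numbers $K_i:=K(E_i,t_i)$ satisfy
$K_{i+1}\le C\,64^iK_i^{1+2/n}$, so $K_i\le2^{-3ni}K_0$ if $K_0$ is small. The
sets $E_i$ then converge in $L^1(B_{1/2})$ to a set $E_\infty$ with
$|(E_0\triangle E_\infty)\cap B_{1/2}|\le8K_0$. The corresponding minimizers
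converge to $\one_{E_\infty}$ in $L^2(B_{1/2})$, and their gradients tend to
zero. As $B_{1/2}$ is connected, $\one_{E_\infty}$ is constant there. Hence
\begin{equation}\label{eq:gap}
 \min\{|B_{1/2}\cap E_0|,\ |B_{1/2}\setminus E_0|\}\le8K_0 .
\end{equation}

Given an integer $N$, choose $i\in\{0,\dots,N-1\}$ with
$|\{i<N\chi<i+1\}|\le\Lambda/N$, and put $E_0:=\{N\chi\ge i+1\}$. This set
contains $\{\chi=1\}$ and is disjoint from $\{\chi=0\}$. The competitor
$\min\{1,(N\chi-i)_+\}$ gives $K_0\le N^2\eps+\Lambda/N$. Choose first $N$ large
and then $\eps$ small, and apply \eqref{eq:gap}.
\end{proof}

\section{Potentials and the Pohozaev identity}\label{sec:potential}

In this section, we attach a potential to each point and use its energy to
measure the tilt. We then prove that this tilt and the number $\alpha$ cannot
both be small.

Fix a nonnegative radial function $\rho\in C_c^\infty(\R^n)$, supported in
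$\{|y|<a\}$, with integral one. Let $\Sigma$ be nonflat and $x\in\Sigma$. Define
\[
 \rho_x:=r(x)^{-2}\rho\bigl(|X-X(x)|/r(x)\bigr)\quad\text{on }P(x),
 \qquad\rho_x:=0\quad\text{elsewhere}.
\]
Let $f_x\in\D$ solve $-\Delta f_x=\rho_x$, and put
\[
 g_x:=\bigl(1-(\nu\cdot\nu(x))^2\bigr)^{1/2},\qquad
 \E(x):=r(x)^{2-n}\int_\Sigma g_x^2|\nabla f_x|^2 .
\]
The quantities $f_x$, $g_x$ and $\E(x)$ are invariant under dilation.

\begin{lemma}\label{lem:f}
Suppose that $r(x)=1$ and write $f=f_x$. Then $0<f\le C$ on $\Sigma$ and
$f\ge c$ on $P(x)$. For $R\ge1$ and $\eta>0$,
\begin{gather}
 \|f\|_{2^*}+\|\nabla f\|_2+\|\nabla f\|_{2^*}
 +\int|A|^2(f^2+|\nabla f|^2)\le C,\label{eq:f1}\\
 \sup_{\Sigma\setminus B_R(x)}f\le CR^{-(n-2)/2},\qquad
 \int_{\{f\le\eta\}}|\nabla f|^2\le C\eta .\label{eq:f2}
\end{gather}
If $\zeta$ is locally Lipschitz and vanishes on $P(x)$, then
\begin{equation}\label{eq:cut}
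 \|(f-\eta)_+\zeta\|_{2^*}^2\le C\int(f-\eta)_+^2|\nabla\zeta|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The upper bound is \eqref{eq:stamp}. The lower bound follows by comparison with
the Dirichlet solution on $P_{10a}(x)$. Since $\int|\nabla f|^2=\int\rho_xf\le C$,
\eqref{eq:f1} follows from Lemma~\ref{lem:hess} and \eqref{eq:sob}. The first
estimate in \eqref{eq:f2} is \eqref{eq:mean} with $q=2^*$. The second follows by
testing the equation with $\min\{f,\eta\}$. Finally, $\varphi:=(f-\eta)_+$ has
compact support, and testing with $\varphi\zeta^2$ gives
$\int|\nabla(\varphi\zeta)|^2=\int\varphi^2|\nabla\zeta|^2$.
\end{proof}

Consider a sequence $(\Sigma_j,p_j)$ with $r(p_j)=1$ and potentials $f_j$. For
fixed $\eta$, the sets $\{f_j>\eta\}$ have bounded area and lie within a bounded
distance of $p_j$. Call a sequence of functions $b_j$ \emph{negligible} if
\[
 |\{f_j>\eta\}\cap\{|b_j|>\eta\}|\to0\qquad\text{for every }\eta>0 .
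\]
The energy bound in \eqref{eq:f2} and the $L^2$ and $L^{2^*}$ bounds for
$\nabla f_j$ show that
\begin{equation}\label{eq:negl}
 b_j\text{ uniformly bounded and negligible}\quad\Longrightarrow\quad
 \int|b_j||\nabla f_j|^2\to0 .
\end{equation}

\begin{proposition}\label{prop:sheet}
There is $\eps_1=\eps_1(n,\Phi)>0$ such that $\alpha(x)+\E(x)\ge\eps_1$ at every
point of every complete nonflat stable hypersurface.
\end{proposition}

\begin{proof}
Suppose instead that $X_j(p_j)=0$, $r(p_j)=1$ and $\alpha(p_j)+\E(p_j)\to0$. We
omit the index $j$ and write
\[
 f=f_p,\qquad g=g_p,\qquad h:=X\cdot\nu(p),\qquad\sigma:=X\cdot\nu,
 \qquad B_R=B_R(p).
\]
Identify $T_p\Sigma$ with $\R^n$. By Lemma~\ref{lem:uc}, the graphs $P_{10a}(p)$
converge to the flat disk $D:=\{|y|<10a\}$. Along a subsequence, $f$ converges
smoothly on compact subsets of $D$ to $\Gamma+m$. Here $\Gamma$ is the Newtonian
potential of $\rho$ in $\R^n$, and $m$ is harmonic.

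\emph{Step 1: $g$ and $\sigma$ are negligible.}
For $g$ this is \eqref{eq:schoen} with $\psi=f$. Fix $s>0$ and put
$\zeta:=\min\{1,(|h|/s-1)_+\}$. This function vanishes on $P(p)$ for large $j$.
Since $|\nabla h|=g$, \eqref{eq:cut} gives
\[
 \|(f-\eta)_+\zeta\|_{2^*}^2\le Cs^{-2}\int_{\{f>\eta\}}g^2\longrightarrow0 .
\]
So $h$ is negligible. So is $\sigma$, because $|\sigma|\le|h|+|X|g$.

\emph{Step 2: $m(0)=0$.}
The tangential part $Y$ of $X$ satisfies $\nabla Y=I+\sigma A$. Let $R\ge1$ and
let $\psi$ be the distance cutoff between $B_R$ and $B_{2R}$. Multiplying the
equation for $f$ by $\psi\,Y\cdot\nabla f$ gives
\[
 \int\rho_p\,Y\cdot\nabla f
 =\int\nabla(\psi Y)(\nabla f,\nabla f)-\tfrac12\dv(\psi Y)|\nabla f|^2 .
\]
We have $|Y||\nabla\psi|\le2$ and $\int|\nabla f|^2=\int\rho_pf$. Therefore
\begin{align*}
 \Bigl|\int\rho_p\Bigl(Y\cdot\nabla f+\frac{n-2}2f\Bigr)\Bigr|
 &\le C\int_{B_{2R}}|\sigma||A||\nabla f|^2
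   +C\int_{\Sigma\setminus B_R}|\nabla f|^2\\
 &\le C\Bigl(\int_{B_{2R}}\sigma^2|\nabla f|^2\Bigr)^{1/2}+CR^{-(n-2)/2},
\end{align*}
by \eqref{eq:f1} and \eqref{eq:f2}. Let $j\to\infty$, using \eqref{eq:negl}, and
then let $R\to\infty$. We find
\[
 \int_{\R^n}\rho\,\Bigl(y\cdot\nabla+\frac{n-2}2\Bigr)(\Gamma+m)=0 .
\]
The same identity on $\R^n$ shows that the contribution of $\Gamma$ vanishes.
Since $\rho$ is radial, the mean value property shows that the contribution of
$m$ is $\frac{n-2}2m(0)$.

\emph{Step 3: comparison with the Euclidean potential.}
Write $\Gamma(y)=\gamma(|y|^2)$, where $\gamma$ is smooth, positive and
nonincreasing. Put $v:=\gamma(|X|^2)-f$. From $\Delta|X|^2=2n+2\sigma H$ and
$|Y|^2=|X|^2-\sigma^2$ we get
\[
 \Delta v=\rho_p-\rho(|X|)+2\gamma'\sigma H-4\gamma''\sigma^2
 \le C(|\sigma||A|+\sigma^2).
\]
By Step 1 and \eqref{eq:f1},
\begin{equation}\label{eq:super}
 \int_{\{f>\eta\}}(\Delta v)_+\to0\qquad\text{for every }\eta>0 .
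\end{equation}
The function $w:=(-v-\eta)_+$ is bounded and vanishes outside $\{f>\eta\}$.
Hence $\int|\nabla w|^2=\int w\Delta v\le o(1)$, and \eqref{eq:sob} shows that
$v_-$ is negligible. In particular $m\le0$. By Step 2 and the maximum principle,
$m\equiv0$. Thus $v\to0$ uniformly on $P(p)$.

Now let $\varphi:=(f-\eta)_+$. Since
$\Delta\varphi^2=2|\nabla f|^2\one_{\{f>\eta\}}-2\varphi\rho_p$,
\eqref{eq:super} gives
\[
 2\int_{\{f>\eta\}}v|\nabla f|^2
 =\int\varphi^2\Delta v+2\int\varphi v\rho_p\le o(1).
\]
The contribution of $v_-$ tends to zero by \eqref{eq:negl}. Consequently,
\begin{equation}\label{eq:dich}
 \int_{\{f>\eta\}}v_+|\nabla f|^2\to0\qquad\text{for every }\eta>0 .
\end{equation}

\emph{Step 4: conclusion.}
Fix a large $R$ and put $b:=\gamma(R^2)/3$. On $B_R\cap\{b<f<2b\}$ we have
$v>b$. By \eqref{eq:dich}, the energy of $\chi:=\min\{1,(f/b-1)_+\}$ in $B_R$
tends to zero. The set $\{\chi>0\}$ has bounded area, and $\chi=1$ on $P(p)$ for
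large $j$. Proposition~\ref{prop:neck} therefore gives
\[
 |B_{R/2}\cap\{f\le b\}|\to0 .
\]
Since $g$ is negligible, $|B_{R/2}\cap\{g>\ell_0\}|\to0$. Lemma~\ref{lem:tilt}
now gives $r(p)\ge cR$ for large $j$, with $c$ independent of $R$. This
contradicts $r(p)=1$.
\end{proof}

\section{Propagation of flatness}\label{sec:prop}

In this section, we remove the term $\E$ from Proposition~\ref{prop:sheet}. At
a point where $\alpha$ is small, the potential must reach a region with a
different tangent plane. We first convert this fact into a Hardy inequality at
a single scale.

\begin{lemma}\label{lem:scale}
There is $\eps_2>0$ such that, for every $s>0$, the set
$U_s:=\{\alpha\le\eps_2,\ s\le r<2s\}$ satisfies
\[
 \int_{U_s}\frac{\varphi^2}{r^2}\le C\int_\Sigma|\nabla\varphi|^2
\]
for all compactly supported Lipschitz functions $\varphi$.
\end{lemma}

\begin{proof}
Take $\eps_2\le\eps_1/2$. Let $\alpha(x)\le\eps_2$ and scale to $r(x)=1$. Write
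$f=f_x$, $g=g_x$ and $P=P(x)$. By Proposition~\ref{prop:sheet} and
Lemma~\ref{lem:f}, there is $\eta=\eta(n,\Phi)>0$ such that $S_x:=\{f>\eta\}$
contains $P$ and
\begin{equation}\label{eq:tilted}
 \int_{S_x}g^2|\nabla f|^2\ge\eps_1/4 .
\end{equation}
For a locally Lipschitz $\psi\ge0$, testing the equation with $(f-\eta)_+\psi$
gives
\begin{equation}\label{eq:transfer}
 \int_{S_x}\psi|\nabla f|^2\le C\int_P\psi+C\|\nabla\psi\|_{L^2(S_x)} .
\end{equation}
Let $\bar\varphi$ be the mean of $\varphi$ on $P$, and put
$Q^2:=\int_{S_x}(|\nabla\varphi|^2+|A|^2\varphi^2)$. Apply \eqref{eq:transfer}
to
\[
 \psi:=|\varphi-\bar\varphi|+g|\varphi|\ \ge\ g^2|\bar\varphi| .
\]
We have $|\nabla g|\le|A|$ everywhere and $g\le\alpha(x)$ on $P$. With
\eqref{eq:tilted} and the Poincar\'e inequality on $P$, we obtain
\[
 \tfrac14\eps_1|\bar\varphi|\le CQ+C\eps_2|\bar\varphi| .
\]
For small $\eps_2$ this yields $\int_P\varphi^2\le CQ^2$. Without the
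normalization, it reads
\begin{equation}\label{eq:local}
 r(x)^{-2}\int_{P(x)}\varphi^2
 \le C\int_{S_x}\bigl(|\nabla\varphi|^2+|A|^2\varphi^2\bigr).
\end{equation}

Choose a maximal $as$-separated set $\{x_i\}\subset U_s$. The sets $P(x_i)$
cover $U_s$. They have bounded overlap, because the disjoint balls
$B_{as/2}(x_i)$ with $P(x_i)\cap P(x_k)\ne\emptyset$ all lie in the single graph
$P_{10a}(x_k)$. The sets $S_{x_i}$ also have bounded overlap. Indeed, suppose
that $N$ of them have a common point, and let $F$ be the sum of their
potentials. Then $0\le-\Delta F\le Cs^{-2}\one_E$ with $|E|\le CNs^n$, so
\eqref{eq:stamp} gives
\[
 N\eta\le\sup F\le CN^{2/n}.
\]
As $n\ge3$, this bounds $N$. Sum \eqref{eq:local} over the $x_i$ and use
\eqref{eq:sob}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prop}]
By Lemma~\ref{lem:uc}, it suffices to prove that
\begin{equation}\label{eq:alpha}
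 \alpha(x)\ge c\qquad\text{for all }x\in\Sigma .
\end{equation}
Suppose instead that $r(p_j)=1$ and $\alpha(p_j)\to0$. Write $f=f_{p_j}$ and
$g=g_{p_j}$. On $\Sigma_j$ define
\begin{equation}\label{eq:k}
 k(y):=\inf\Bigl\{\int_\gamma\frac{ds}{r}:\ \gamma\text{ is a path from }p_j
 \text{ to }y\Bigr\}.
\end{equation}
Then $|\nabla k|\le1/r$. Since $r$ is $1$-Lipschitz, $|\log r|\le k$.

Fix $L\ge1$. A point of $\{k\le L+2\}$ is joined to $p_j$ by a path whose length,
and the values of $1/r$ along it, are bounded in terms of $L$. By
Lemma~\ref{lem:uc}, $\alpha$ and $g$ tend to zero uniformly on $\{k\le L+1\}$.
For large $j$, this set is therefore covered by at most $CL$ of the sets $U_s$
with $s$ dyadic.

The function $\zeta:=\min\{1,(k-1)_+/L\}$ vanishes on $P(p_j)$. For $\eta>0$,
\eqref{eq:cut} and Lemma~\ref{lem:scale} give
\[
 \|(f-\eta)_+\zeta\|_{2^*}^2
 \le\frac{C}{L^2}\int_{\{k\le L+1\}}\frac{(f-\eta)_+^2}{r^2}\le\frac CL .
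\]
Hence $|\{f>2\eta\}\cap\{k>L+1\}|\le C(\eta^2L)^{-n/(n-2)}$. Letting first
$j\to\infty$ and then $L\to\infty$, we see that $g$ is negligible. By
\eqref{eq:negl}, $\E(p_j)\to0$. This contradicts Proposition~\ref{prop:sheet}.
\end{proof}

We next draw three consequences of \eqref{eq:alpha}. For area minimizers, Hardy
inequalities like \eqref{eq:hardy} are due to Lohkamp \cite{Loh}.

\begin{proposition}\label{prop:cons}
Let $\Sigma$ be complete and nonflat, and let $p\in\Sigma$. Then
\begin{align}
 \int\frac{\varphi^2}{r^2}&\le C\int|\nabla\varphi|^2
   &&\text{for }\varphi\in\D,\label{eq:hardy}\\
 \int_{B_{2R}(p)}|A|^q&\ge c_qR^{n-q}
   &&\text{for }q>0,\ R\ge r(p),\label{eq:growth}\\
 \inf_{B_{r(p)}(p)}(X-X(p))\cdot e&<-\eps_3\,r(p)
   &&\text{for }e\in\mathbb S^n,\label{eq:side}
\end{align}
where $c_q=c_q(n,\Phi)>0$ and $\eps_3=\eps_3(n,\Phi)>0$.
\end{proposition}

\begin{proof}
By \eqref{eq:alpha} and the Schauder estimates, $|A|\ge c/r(x)$ on some ball of
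radius $c\,r(x)$ inside $P_{2a}(x)$. Together with the Poincar\'e inequality on
$P_{2a}(x)$, this gives
\[
 \int_{P_{2a}(x)}\frac{\varphi^2}{r^2}
 \le C\int_{P_{2a}(x)}\bigl(|\nabla\varphi|^2+|A|^2\varphi^2\bigr),
 \qquad r(x)^{n-q}\le C_q\int_{P_{2a}(x)}|A|^q .
\]
For each $y$, the integral of $r(x)^{-n}$ over $\{x:y\in P_{2a}(x)\}$ lies
between two positive constants. Multiply both inequalities by $r(x)^{-n}$.
Integrating the first over $x\in\Sigma$ and using \eqref{eq:sob} gives
\eqref{eq:hardy}. Integrating the second over $x\in B_R(p)$, where $r\le2R$, and
using $|B_R(p)|\ge cR^n$ gives \eqref{eq:growth}.

For \eqref{eq:side}, scale to $r(p)=1$ and put $h:=(X-X(p))\cdot e$. Then
$\nabla^2h=(\nu\cdot e)A$, so $\tr(\Psi\nabla^2h)=0$. If $h\ge-\eps_3$ on
$B_1(p)$, the Harnack and Schauder estimates give
$|\nabla h|+|\nabla^2h|\le C\eps_3$ on $P(p)$. Since
$(\nu\cdot e)^2=1-|\nabla h|^2$, we get $\alpha(p)\le C\eps_3$. For small
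$\eps_3$ this contradicts \eqref{eq:alpha}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
Part (i) follows from \eqref{eq:growth}. For (ii), take $\eps=\eps_3/2$. By
completeness, $X\cdot e+2\eps\,d(p,\cdot)$ attains its minimum at some point $x$.
Then $(X-X(x))\cdot e\ge-\eps_3\,d(x,\cdot)$. This contradicts \eqref{eq:side} at
$x$ unless $\Sigma$ is flat.

For (iii), let $X_1,X_2$ be the two immersions. Put $F(x,y):=|X_1(x)-X_2(y)|$ and
$\delta:=\inf F>0$. If one hypersurface is a hyperplane, the claim follows from
(ii). Suppose that neither is. Ekeland's principle gives points $(x_j,y_j)$ with
$F(x_j,y_j)\to\delta$ and
\[
 F(x,y)\ge F(x_j,y_j)-j^{-1}\bigl(d(x,x_j)+d(y,y_j)\bigr).
\]
We may assume that $s_j:=r(x_j)\le r(y_j)$ and that $s_j\to s\in[0,\infty]$.

Suppose that $s=0$. Let $e_j$ be the unit vector in the direction of
$X_1(x_j)-X_2(y_j)$. On $B_{s_j}(x_j)$ the last inequality gives
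\[
 (X_1-X_1(x_j))\cdot e_j\ge-s_j/j-s_j^2/(2\delta),
\]
contrary to \eqref{eq:side}.

Suppose that $0<s<\infty$. After translation, graphs of a fixed size around $x_j$
and $y_j$ subconverge to hypersurfaces $M_1,M_2$ whose distance $\delta$ is
attained at their centers $x,y$. Then $M_2+x-y$ touches $M_1$ from one side.
Since $\Phi$ is even, both solve the same graph equation, so they coincide near
$x$. Every nearby point of $M_1$ then realizes the distance and has normal
parallel to $x-y$. Thus $M_1$ is flat near $x$, contrary to \eqref{eq:prop}.

Suppose that $s=\infty$, and dilate by $1/s_j$. The two graphs are disjoint and
their centers approach each other, so they have a common limit near the center.
Write the second as a normal graph $w_j$ over the first. Then
$|w_j|\ge\delta/s_j$, with asymptotic equality at $x_j$. By Harnack's inequality,
$s_j|w_j|/\delta$ subconverges to a solution $\phi\ge1$ of $\LL\phi+V\phi=0$ that
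equals one at the center. The strong maximum principle gives $\phi\equiv1$ and
$V\equiv0$. This again contradicts \eqref{eq:prop}.
\end{proof}

\section{An area bound from the Green function}\label{sec:green}

In this section, $\Phi$ is the area integrand. A weighted monotonicity formula
bounds the density of the region where the Green function is not small.
Proposition~\ref{prop:neck} then shows that this region contains a whole
intrinsic ball.

We use three standard consequences of the Sobolev inequality \cite{SC}. The
function $G=G(\cdot,y)$ satisfies $G\le C\,d(\cdot,y)^{2-n}$. For $t>0$,
$\min\{G,t\}$ belongs to $\D$ and has energy at most $t$. Hence
$|\{G>t\}|\le Ct^{-n/(n-2)}$. We also note that $\Delta v\ge-K$ in $B_s(z)$
implies
\begin{equation}\label{eq:mean2}
 v(z)\le C\Bigl(s^{-n}\int_{B_s(z)}v_+^2\Bigr)^{1/2}+Ks^2 .
\end{equation}
To see this, apply \eqref{eq:mean} to the positive part of
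$v+\frac K{2n}(|X-X(z)|^2-s^2)$.

\begin{proof}[Proof of Theorem~\ref{thm:green}]
Normalize so that $R=1$ and $X(x)=0$. Constants may now depend on $\eta$. Put
$t:=\eta/10$.

\emph{Step 1: smoothing the pole.}
Choose $M=M(n)$ with $G<M$ on $B_{1/2}(x)$, and let $\bar G:=\min\{G,M\}$. For
$\lambda>0$, let $v\in W^{1,2}(\Sigma)$ solve
$\lambda v-\Delta v=-\Delta\bar G$. Then $v\ge0$ and $\lambda\int v^2\le M$. As
$v$ is subharmonic in $B_{1/2}(x)$, \eqref{eq:mean} gives $v(x)\le\eta/2$ for a
suitable $\lambda=\lambda(n,\eta)$. The function $u:=\bar G-v\in\D$ satisfies
$-\Delta u=\lambda v\ge0$, so it is nonnegative. Thus
\[
 0\le u\le\bar G,\qquad|\Delta u|\le C,\qquad u(x)\ge5t .
\]
In particular, $\{u>t\}$ is relatively compact and has area at most $C$.

\emph{Step 2: weighted monotonicity.}
Put $\Sigma(s):=\{|X|<s\}$, $w:=(u-t)_+^n$ and $I(s):=s^{-n}\int_{\Sigma(s)}w$.
Then
\[
 \Delta w\ge c|\nabla u|^2\one_{\{u>2t\}}-Cw^{1-1/n},\qquad
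 \int_{\Sigma(s)}w^{1-1/n}\le Cs^{n-1}I(s)^{1-1/n},
\]
where the second bound is H\"older's inequality on $\{u>t\}$. The mean value
formula for minimal submanifolds \cite[Chapter~1]{CM11} gives, in the sense of
distributions,
\begin{align*}
 I'(s)&\ge\tfrac12s^{-n-1}\int_{\Sigma(s)}(s^2-|X|^2)\Delta w\\
 &\ge cs^{1-n}\int_{\Sigma(s/2)\cap\{u>2t\}}|\nabla u|^2-CI(s)^{1-1/n}.
\end{align*}
Since $w$ has compact support, $\sup I$ is finite, and $I(s)\le C$ for $s\ge1$.
Integration gives $\sup I\le C+C(\sup I)^{1-1/n}$, so $I\le C$. It follows that
\begin{equation}\label{eq:dens}
 |\Sigma(s)\cap\{u>2t\}|\le\Lambda s^n\qquad\text{for all }s>0,
\end{equation}
and that
\[
 \int_0^1\Bigl(s^{2-n}\int_{\Sigma(s)\cap\{u>2t\}}|\nabla u|^2\Bigr)\frac{ds}s
 \le C .
\]
Hence, for each small $\eps>0$, there is $s\in[s_0,\eps]$ at which the expression
in parentheses is at most $\eps$, where $s_0=s_0(n,\eta,\eps)>0$.

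\emph{Step 3: a lower bound on an intrinsic ball.}
For small $\eps$, \eqref{eq:mean2} applied to $u-4t$ gives
$|\{u>4t\}\cap B_{s/2}(x)|\ge cs^n$. Apply Proposition~\ref{prop:neck} in
$B_s(x)\subset\Sigma(s)$ to $\chi:=\min\{1,(u/t-3)_+\}$. It shows that
$s^{-n}|\{u\le3t\}\cap B_{s/2}(x)|$ is as small as we wish once $\eps$ is small.
Now apply \eqref{eq:mean2} to $3t-u$. For a suitable $\eps=\eps(n,\eta)$ we obtain
\begin{equation}\label{eq:lower}
 u>2t\qquad\text{on }B_{s/4}(x).
\end{equation}

\emph{Step 4: the extrinsic component.}
For an integer $N$ put $\tau:=s/(16N)$. Suppose that the component of
$\Sigma(\tau)$ through $x$ leaves $B_{s/8}(x)$. It then contains points $x_i$ with
$d(x,x_i)=2i\tau$ for $i=1,\dots,N$. The balls $B_\tau(x_i)$ are disjoint, have
area at least $c\tau^n$, and lie in $B_{s/4}(x)\cap\Sigma(2\tau)$. By
\eqref{eq:dens} and \eqref{eq:lower}, $cN\le2^n\Lambda$. Fix a larger $N$ and put
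$\beta:=s_0/(16N)$. Then $\Omega\subset B_{s/8}(x)$, and \eqref{eq:area} follows
from \eqref{eq:dens} and \eqref{eq:lower}.

For the last assertion, suppose that the upper limit is positive. The
corresponding components $\Omega$ exhaust $\Sigma$, so \eqref{eq:area} holds with
$\Sigma$ in place of $\Omega$. Since unit balls have area at least $c$, the
immersion is proper. Conversely, assume Euclidean area growth and let $\psi$ be
the distance cutoff between $B_R(x)$ and $B_{2R}(x)$. With $G=G(x,\cdot)$,
\[
 1=\Bigl(\int\nabla G\cdot\nabla\psi\Bigr)^2
 \le CR^{n-2}\sup_{\Sigma\setminus B_R(x)}G .
\]
By the maximum principle the supremum is attained at distance $R$ from $x$. So
the upper limit is positive.
\end{proof}

\section{Proof of the compactness theorem}\label{sec:compact}

In this section, we pass to the limit. Propagation of flatness gives (a). The
Hardy inequality, applied to a function and to its gradient, gives (b). For (c)
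we show that the Green function stays positive at singular points of finite
area, so that Theorem~\ref{thm:green} applies to the approximating
hypersurfaces.

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Let $k_j$ be defined on $\Sigma_j$ by \eqref{eq:k}. On $\{k_j\le L\}$ the
regularity scale lies in $[e^{-L},e^L]$. This set is therefore covered by a number
of graphs $P(x)$ that is bounded independently of $j$. The usual diagonal and
patching argument for local graphs (see \cite{Bre}) gives a subsequence
converging to a stable hypersurface $(\Sigma,p)$. The functions $r\circ\iota_j$
converge locally uniformly to a positive $1$-Lipschitz function $r_\infty$, and
$\Sigma$ is complete for the length element $ds/r_\infty$. Let $k$ be the distance
from $p$ for this length element.

\emph{Proof of \textup{(a)}.}
The closed ball of radius $r_\infty(x)/2$ about any $x\in\Sigma$ is compact. Hence
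$r_\infty\to0$ at every point of $\Sing$. Theorem~\ref{thm:prop} passes to the
limit and gives
\[
 \sup_{B_{r_\infty(x)/2}(x)}|A|\ge c/r_\infty(x).
\]
This proves (a).

\emph{Proof of \textup{(b)}.}
Let $\varphi\in W^{1,2}(\Sigma)$ be orthogonal to $C_c^\infty(\Sigma)$, so that
$\Delta\varphi=\varphi$. Fix $\xi\in C_c^\infty(\Sigma)$. Let
$u_j\in W^{1,2}(\Sigma_j)$ solve $u_j-\Delta u_j=\xi\circ\iota_j^{-1}$, with the
right side extended by zero. Then $u_j$, $\nabla u_j$ and $\Delta u_j$ are bounded
in $L^2$. By Lemma~\ref{lem:hess} and \eqref{eq:hardy}, so are $u_j/r$ and
$|\nabla u_j|/r$. A subsequential limit $u$ satisfies
\[
 u-\Delta u=\xi\quad\text{on }\Sigma,\qquad
 \int_\Sigma\frac{u^2+|\nabla u|^2}{r_\infty^2}<\infty .
\]
The function $\zeta_L:=\min\{1,(L+1-k)_+\}$ has compact support. For large $L$,
Green's identity gives
\[
 \Bigl|\int\xi\varphi\Bigr|
 =\Bigl|\int(\varphi\nabla u-u\nabla\varphi)\cdot\nabla\zeta_L\Bigr|
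 \le\|\varphi\|_{W^{1,2}}
 \Bigl(\int_{\{k\ge L\}}\frac{u^2+|\nabla u|^2}{r_\infty^2}\Bigr)^{1/2}.
\]
The right side tends to zero as $L\to\infty$. Since $\xi$ was arbitrary,
$\varphi=0$.

\emph{Proof of \textup{(c)}.}
We first show that
\begin{equation}\label{eq:Gpos}
 \liminf_{x\to z}G(p,x)>0\qquad\text{for }z\in\Sing_0 .
\end{equation}
Choose $\tau>0$ such that $W:=\{x\in\Sigma:d(x,z)<4\tau\}$ has finite area. Let
$u\in W^{1,2}(\Sigma)$ solve $\lambda u-\Delta u=\lambda\one_W$. Then $0\le u\le1$,
the function $1-u$ is subharmonic in $W$, and $\int_W(1-u)^2\to0$ as
$\lambda\to\infty$. Products of powers of $1-u$ with distance cutoffs vanishing
outside $W$ lie in $W^{1,2}(\Sigma)$. By (b), they may be used in the equation and
in the Sobolev inequality. The proof of \eqref{eq:mean} therefore applies, and for
a fixed large $\lambda$ it gives $u\ge1/2$ on $\{d(\cdot,z)<\tau\}$.

On the other hand, $u(x)\le\lambda\int_WG(x,y)\,dy$. Estimate \eqref{eq:stamp} does
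not need completeness. So there is a compact set $K\subset W$ with
$\lambda\int_{W\setminus K}G(x,y)\,dy\le1/4$ for all $x$. Hence
$\int_KG(x,y)\,dy\ge1/(4\lambda)$ for $x$ near $z$. Harnack's inequality for
$G(x,\cdot)$ on a connected relatively compact neighborhood of $K\cup\{p\}$ now
gives \eqref{eq:Gpos}.

Next let $z\in\Sing$ be any point with $\limsup_{x\to z}G(p,x)>2\eta>0$. There are
points $x$ arbitrarily close to $z$ with $G(p,x)>2\eta$ and $r_\infty(x)<1/4$. Put
$x_j:=\iota_j(x)$. For large $j$ we have $d(p_j,x_j)\ge1/2$, because $r$ is
$1$-Lipschitz. We also have $G_j(p_j,x_j)>\eta$, because $G$ is the supremum of the
Dirichlet Green functions of compact domains in $\Sigma$.

Theorem~\ref{thm:green} gives a radius $s=s(n,\eta)>0$ such that the components
$\Omega_j$ of $\{|X_j-X_j(x_j)|<s\}$ through $x_j$ are relatively compact and have
uniformly bounded area. In particular, they are properly immersed in these
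Euclidean balls. Choose $x$ with $d(x,z)<s/4$. Every compact subset of $B_{s/2}(x)$
is mapped into $\Omega_j$ for large $j$. So $B_{s/2}(x)$ has finite area, and
$z\in\Sing_0$. This proves the last statement of (c).

Finally, apply Proposition~\ref{prop:SS} to the $\Omega_j$, and let $Z$ be the
resulting set. If $z'\in\Sing$ satisfies $d(x,z')<s/2$ and $X(z')\notin Z$, then
$|A|$ is bounded near $z'$, contrary to (a). Thus $X$ maps a neighborhood of $z$ in
$\Sing$ into a set of dimension at most $n-7$. By \eqref{eq:Gpos} this applies to
every $z\in\Sing_0$, and countably many such neighborhoods cover $\Sing_0$.
\end{proof}

\end{document}
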